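\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CB}{\mathcal B}\newcommand{\CC}{\mathcal C}
\newcommand{\CX}{\mathcal X}\newcommand{\CH}{\mathcal H}
\newcommand{\FZ}{\mathfrak Z}\newcommand{\ff}{\mathfrak f}
\newcommand{\E}{\mathsf E}\newcommand{\St}{\mathsf S}
\newcommand{\Zb}{\mathbb Z}\newcommand{\Rb}{\mathbb R}
\newcommand{\one}{\mathbf 1}\newcommand{\BX}{{}^{\CB}\CX}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sk}{Sk}\DeclareMathOperator{\Ad}{Ad}

\begin{document}
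\title{Enriched fusion categories: lattice models and gapless edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every completely rational conformal net $A$ and every unitary fusion category $\CX$ enriched in $\CB=\mathrm{Rep}(A)$, we construct a translation invariant, finite-range commuting projector Hamiltonian on a planar lattice of separable Hilbert spaces. We prove that its anyons form the $E_1$-center of the enriched category $\BX$. On a rectangle, $A$ acts locally along the boundary, and the ground spaces are exactly the representations of $A$ given by the hom objects of $\BX$. Thus the gapless edges proposed by Kong and Zheng, with conformal nets as chiral algebras, all occur in exactly solvable models. In particular, the $SU(N)_k$, Ising and Fibonacci anyon theories have strictly two-dimensional commuting projector models with infinite-dimensional sites.
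\end{abstract}

\tableofcontents

\section{Introduction}

Levin and Wen \cite{LW05} associated to every unitary fusion category $\CX$ a two-dimensional Hamiltonian made of commuting projectors. Its anyons form the Drinfeld center $\FZ_1(\CX)$ (see \cite{BK26} for a proof in infinite volume), and $\CX$ describes a gapped edge \cite{KK12}. Many anyon theories, including the basic examples from the quantum Hall effect, are not Drinfeld centers of fusion categories. Kong and Zheng \cite{KZ18b,KZ20} proposed that a gapless edge of such a theory is described by a rational chiral algebra, with representation category $\CB$, and a $\CB$-enriched fusion category $\BX$. The bulk should be the center of $\BX$ defined in \cite{KZ18a}. Kong, Yuan, Zhang and Zheng \cite{KYZZ21} identified this center with the $E_1$-center $\FZ_1(\BX)$ and computed it.

The proposal was reached by macroscopic arguments, and it has lacked a counterpart of the Levin--Wen model. With finite-dimensional sites none is expected, since commuting projectors then force the chiral central charge to vanish \cite{Kit06,KS20}. Chiral anyons do occur in solvable models on the surface of a three-dimensional system \cite{WW12,GHK+24}, and in planar systems whose observables are not given as a tensor product over sites \cite{Haa23,JNP25,FLPS26}. With infinite-dimensional sites, commuting projectors can produce a Hall conductance \cite{DW21}. The two works closest to ours also use such sites. Sopenko \cite{Sop23} built lattice states from a rational vertex operator algebra by perforating the plane, and argued that they carry the expected topological order. Jones, Sopenko and Thorngren \cite{JST26} connected holomorphic conformal nets with quantum cellular automata and with chiral invertible phases, which have no anyons.

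\medskip
In this work, we construct the missing models, taking the chiral algebra to be a completely rational conformal net. For every $\BX$ we give a commuting projector Hamiltonian on a planar lattice with one copy of $\ell^2$ per site, and prove that its anyons form $\FZ_1(\BX)$ as a braided category (Theorem \ref{thm:bulk}). The same model on a rectangle has the prescribed edge (Theorem \ref{thm:edge}). After adding local boundary terms, its spectrum below the bulk gap is exactly the conformal spectrum of a hom object of $\BX$, at every system size (Corollary \ref{cor:spectrum}). We do not prove that all gapless edges are of this form, and we do not reach modular categories whose Witt class does not come from conformal nets.

The main step is Theorem \ref{thm:net}: the observables of a lattice of $\CB$-anyons with infinite multiplicities factorize locally into type I factors. The picture of a perforated plane is taken from \cite{Sop23}, and the removal of fusion constraints by infinite multiplicities appears in one dimension in \cite{BJ26}. The analytic input is the theory of multi-interval subfactors \cite{KLM01}.

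\medskip
Section \ref{sec:anyon} introduces anyon lattices and computes their sectors. Sections \ref{sec:center} and \ref{sec:net} factorize the anyon lattices of Drinfeld centers and of conformal nets. Section \ref{sec:enriched} combines the two cases to obtain the bulk and the edge.

\medskip
All Hilbert spaces are separable, and all tensor categories and functors are unitary. We write $\overline{\CB}$ for $\CB$ with the reversed braiding, and $\vee$ for the join of von Neumann algebras.

\section{Anyon lattices}\label{sec:anyon}

In this section, we recall the algebra of observables of a lattice of anyons. We show that a local factorization of this algebra gives a spin system with the same anyons.

\subsection{Definitions and basic properties}

Let $\CC$ be a modular tensor category. Let $\CC^\oplus$ be the braided category of objects $\bigoplus_{c\in\Irr\CC}c\otimes M_c$, where the $M_c$ are Hilbert spaces, and bounded morphisms. An object is \emph{ample} if all $M_c$ are infinite-dimensional. Any two ample objects are unitarily isomorphic. The product of an ample object with a nonzero object is ample.

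We use the calculus of ribbon diagrams in $\Rb^2\times[0,1]$, with composition along the last coordinate. Tensor factors are ordered from west to east, and in the braiding $c\otimes d\to d\otimes c$ the strand $c$ passes south of $d$. A finite set of labeled framed points of the plane has a tensor product, defined up to a canonical unitary. It is obtained by moving the points onto a line, and two ways of doing this differ by a framed braid.

\begin{defn}[cf.\ \cite{JNP25}]
Let $R\in\CC^\oplus$ be ample. Let $V\subset\Rb^2$ be a locally finite set of framed points, by default $V=\Zb^2$. For a closed topological disk $D$ whose boundary avoids $V$, let $R_D$ be the tensor product of copies of $R$ placed on $D\cap V$, and put $\E(D)=\End(R_D)$. For $D\subset D'$, an isotopy of $D'$ gives $R_{D'}\simeq R_D\otimes R^{\otimes k}$. The embedding $\E(D)\to\E(D')$, $x\mapsto x\otimes1$, is independent of the isotopy by naturality of the braiding. The \emph{anyon lattice} $\E_\CC$ is the C*-inductive limit of the algebras $\E(D)$.
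\end{defn}

Algebras of disjoint disks commute. If $Y$ is a point, an embedded tree or a rectangle, then $R_Y$ and $\E(Y)$ refer to a thin neighborhood of $Y$. We fix an isometry $\iota:\one\to R$. We put $p=\iota\iota^*$, and write $p_f\in\E(f)$ for its copy at $f\in V$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item If $T$ is a finite embedded tree with vertex set $T\cap V$ and at least one edge, then $\E(T)=\bigvee_e\E(e)$, where $e$ runs over its edges.
\item An element of $\E(D)$ that commutes with $\E_\CC$ is a scalar, provided $V$ is infinite.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By removing leaves, it is enough to show that $\End(R\otimes R)\otimes1$ and $1\otimes\End(R\otimes Q)$ generate $\End(R\otimes R\otimes Q)$. By ampleness there is an isometry $v\in\End(R\otimes R)$ with $vv^*=p\otimes1$. For $x\in\End(R\otimes R\otimes Q)$ we have $vxv^*=p\otimes y$ with $y\in\End(R\otimes Q)$. Then $x=v^*(1\otimes y)v$.

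(2) Such an element $x$ acts by a scalar $x_c$ on the $c$-isotypic part of $R_D$. The element $x\otimes1$ is central in $\End(R_D\otimes R)$, and every $c\otimes R$ contains $\one$. So all $x_c$ are equal.
\end{proof}

\begin{defn}
An \emph{on-site structure} on $\E_\CC$ is a family of mutually commuting type I factors $F_s$, called \emph{sites}. Each site has a position in the plane, and each bounded set contains finitely many sites. We require that the family is invariant under translation by $2\Zb^2$, and that for some $r>0$:
\begin{enumerate}
\item each $F_s$ is a von Neumann subalgebra of $\E(D)$ for a disk $D$ within distance $r$ of $s$;
\item for each edge $e$ of $\Zb^2$, the algebra $\E(e)$ lies in the join of the sites within distance $r$ of $e$.
\end{enumerate}
\end{defn}

Commuting type I factors generate their tensor product. So by Lemma \ref{lem:basic}, an on-site structure identifies $\E_\CC$ with the quasi-local algebra of a spin system, and this identification moves supports by a bounded distance. Grouping the sites in each period cell gives a square lattice with one copy of $\ell^2$ per site. On-site structures on $\E_\CC$ and $\E_{\CC'}$ give one on $\E_{\CC\boxtimes\CC'}=\E_\CC\otimes\E_{\CC'}$. Here and below, local algebras are tensored as von Neumann algebras.

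\subsection{The vacuum state and its sectors}

Write $p_Y=\prod_{f\in Y\cap V}p_f$. Strands labeled by $\one$ can be erased, so for $D\subset D'$ we have
\begin{equation}\label{eq:compress}
p_{D'\setminus D}\,\E(D')\,p_{D'\setminus D}=\E(D)\,p_{D'\setminus D}.
\end{equation}
In particular there is a state $\omega$ such that
\begin{equation}\label{eq:ltqo}
p_D\,x\,p_D=\omega(x)\,p_D,\qquad x\in\E(D).
\end{equation}
It is the only state that takes the value $1$ on every $p_f$.

For $c\in\Irr\CC$, let $K_c$ be the Hilbert space limit of the spaces $\Hom(c,R_D)$ under insertions of $\iota$. Let $\pi_c$ be the representation of $\E_\CC$ on $K_c$. The joint range of the $p_f$ with $f\notin D$ is $\Hom(c,R_D)$. If $D$ meets $V$, these spaces are irreducible and mutually inequivalent $\E(D)$-modules. Hence the $\pi_c$ are irreducible and mutually inequivalent. The representation $\pi_\one$ is the GNS representation of $\omega$.

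Now fix an on-site structure, and let $\mathfrak A(Y)$ be the quasi-local algebra of the sites in $Y$. A \emph{sector} is a representation $\pi$ such that $\pi|_{\mathfrak A(\Delta^c)}\simeq\pi_\one|_{\mathfrak A(\Delta^c)}$ for every infinite cone $\Delta$. We also allow $\pi=0$. When Haag duality for cones holds up to a bounded distance, sectors form a braided tensor category \cite{Naa11,Oga22,BBC+24}, as follows. A sector is realized on $K_\one$ so that it acts trivially outside a fixed cone, and the tensor product is composition. The braiding of $\rho$ with $\sigma$ is $u^*\rho(u)$, where the unitary $u$ transports $\sigma$ to a distant cone on the clockwise side. Here $\rho$ is extended normally to the weak closure of a cone algebra containing $u$. The finite direct sums of irreducible sectors form the \emph{category of anyons}.

The following result is close to the sector theory of braided spin systems in \cite{FLPS26}. We prove the version that we need.

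\begin{prop}\label{prop:sectors}
Suppose that $\E_\CC$ has an on-site structure.
\begin{enumerate}
\item There is $r'>0$ such that $\pi_\one(\mathfrak A(\Delta^c))'\subset\pi_\one(\mathfrak A(\Delta^{+}))''$ for every cone $\Delta$, where $\Delta^+$ is its $r'$-neighborhood.
\item Every sector is a direct sum of representations $\pi_c$, and the category of anyons is braided equivalent to $\CC$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Choose a simple bi-infinite path in the dual lattice that runs outside $\Delta$, at a bounded distance greater than $r+1$ from it. It cuts the plane into two parts $N\supset\Delta$ and $N'$. The lattice points of each part span a connected graph. Decomposing by total charge gives
\[
K_\one=\bigoplus_c K_c(N)\otimes K_{c^*}(N'),
\]
where $K_c(N)$ is defined using disks in $N$. As above, the $K_c(N)$ are irreducible and inequivalent representations of the algebra $\E(N)$ generated by these disks, and likewise for $N'$. So $\E(N')'=\E(N)''$ on $K_\one$. Lemma \ref{lem:basic} gives $\E(N')\subset\mathfrak A(\Delta^c)$ and $\E(N)\subset\mathfrak A(\Delta^+)$, and (1) follows.

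(2) \emph{Construction of sectors.} For each nonzero $c\in\CC$ choose a unitary $a_c:c\otimes R\to R$. Let $\gamma$ be a ray that starts at $f_0\in V$ and avoids the rest of $V$. For a convex disk $D\ni f_0$, let $U_D:c\otimes R_D\to R_D$ be the unitary that brings a $c$-strand from outside $D$ along $\gamma$ to $f_0$ and applies $a_c$ there. The formulas
\[
\rho_c(x)=U_D(1_c\otimes x)U_D^*,\qquad x\in\E(D),
\]
are compatible as $D$ grows. They define a locally normal endomorphism $\rho_c$ of $\E_\CC$, which fixes the algebra of every disk disjoint from $\gamma$. For simple $c$, the $U_D$ and the isomorphisms $\Hom(\one,c\otimes R_D)\simeq\Hom(c^*,R_D)$ give $\pi_\one\circ\rho_c\simeq\pi_{c^*}$, for any ray. Taking $\gamma$ deep inside a given cone shows that $\pi_\one\circ\rho_c$ is a sector.

\emph{Completeness.} Let $\pi$ be a sector. It is locally normal, since each bounded set avoids some cone. Take two opposite narrow cones $\Delta_1,\Delta_2$ and an exhaustion of the plane by disks $D_n$. All but finitely many $p_f$ lie in $\mathfrak A(\Delta_1^c)$ or $\mathfrak A(\Delta_2^c)$. The product of those $p_f\in\mathfrak A(\Delta_i^c)$ with $f\notin D_n$ increases strongly to $1$ in $\pi_\one$, hence also in $\pi$. Therefore $Q_n=\prod_{f\notin D_n}\pi(p_f)$ increases to $1$. The range of $Q_n$ is a normal $\E(D_n)$-module, so it is a sum of modules $\Hom(c,R_{D_n})$. By \eqref{eq:compress}, a vector in such a summand defines the same functional as the corresponding vector of $K_c$. Thus $\pi$ is a direct sum of representations $\pi_c$.

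\emph{Tensor product.} Fix $\gamma$, pointing roughly west. Send $t:c\to d$ to $a_d(t\otimes1)a_c^*\in\E(f_0)$. Bringing in $d$ and then $c$ along $\gamma$ is the same as bringing in $c\otimes d$ and absorbing it by $a_c(1\otimes a_d)$. So
\[
a_{c\otimes d}(1\otimes a_d^*)a_c^*:\rho_c\rho_d\to\rho_{c\otimes d}
\]
is a natural unitary intertwiner. Both resulting maps $\rho_b\rho_c\rho_d\to\rho_{b\otimes c\otimes d}$ equal $a_{b\otimes c\otimes d}(1\otimes1\otimes a_d^*)(1\otimes a_c^*)a_b^*$. Hence $c\mapsto\rho_c$ is a tensor functor. By the previous steps it is an equivalence onto the category of anyons.

\emph{Braiding.} Let $\gamma'$ be a ray on the clockwise side of $\gamma$, starting at $f_1$, with endomorphisms $\rho'_d$. Let $u_n$ be the local unitary that extracts a $d$-strand at $f_0$ by $a_d^*$, moves it along $\gamma$ to distance $n$, across to $\gamma'$ and back to $f_1$, and absorbs it there. On any fixed local algebra, $u_n$ intertwines $\rho_d$ and $\rho_d'$ for large $n$. On each subspace $\Hom(\one,R_D)$, the sequences $u_n$ and $u_n^*$ are eventually constant. So $u_n$ converges strongly to a unitary transporter $u$. On a cone containing both rays, $\rho_c$ is unitarily implemented, because it is a sector. Thus $u^*\rho_c(u)=\lim u_n^*\rho_c(u_n)$.

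The operator $\rho_c(u_n)$ extracts a $c$-strand, parks it far out on $\gamma$, performs $u_n$, and brings the $c$-strand back. In $u_n^*\rho_c(u_n)$ the trip of the $d$-strand to $f_1$ cancels against its return. What remains is that $d$ steps to the north while $c$ passes. So for every $n$,
\[
u_n^*\rho_c(u_n)=a_d(1\otimes a_c)(\beta_{c,d}\otimes1)(1\otimes a_d^*)a_c^*,
\]
where $\beta$ is the braiding of $\CC$. This says that the functor is braided.
\end{proof}

\section{Anyon lattices of Drinfeld centers}\label{sec:center}

In this section, we use string-nets to put an on-site structure on the anyon lattice of a Drinfeld center.

Let $\CX$ be a fusion category, let $\ff:\FZ_1(\CX)\to\CX$ be the forgetful functor, and let $\Ind$ be its adjoint. Put $U=\bigoplus_{x\in\Irr\CX}x\otimes\ell^2$ and $R=\Ind(U)$. The object $R$ is ample, since $\Hom(z,R)=\Hom(\ff z,U)$.

For a rectangle $\Lambda\subset\Zb^2$, let $\Gamma_\Lambda$ be the part of the dual lattice formed by the unit squares centered at the points of $\Lambda$. In each square, draw a \emph{tail} labeled by $U$ from the south-west corner to a hole at the center. We allow outer legs at the vertices of the boundary cycle, and denote the tensor product of their labels by $w$. The \emph{string-net space} is the Hilbert space
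\begin{equation}\label{eq:sk}
\Sk(\Lambda;w)=\bigoplus_{\text{edge labelings by }\Irr\CX}\ \ \bigotimes_{\text{vertices }v}\Hom_\CX(\one,\text{product of the labels at }v).
\end{equation}
It is the space of $\CX$-labeled diagrams on the perforated rectangle. We use two standard properties of these spaces (see \cite{Kir11}, and \cite{GHK+24} for the unitary version). They extend to the label $U$ by taking direct sums.
\begin{itemize}
\item[(S1)] There is a natural unitary $\Sk(\Lambda;w)\simeq\Hom_\CX(w,\ff(R_\Lambda))$. It identifies $\E(\Lambda)$ with the bounded families of operators on the spaces $\Sk(\Lambda;w)$ that commute with gluing annular diagrams to the outer boundary.
\item[(S2)] Let $\Lambda\subset\Lambda'$. For fixed labels outside $\Gamma_\Lambda$, the corresponding summand of $\Sk(\Lambda';w)$ has a tensor factor $\Sk(\Lambda;w')$. The subalgebra $\E(\Lambda)\subset\E(\Lambda')$ acts on this factor as in (S1).
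\end{itemize}
Gluing an annular diagram changes only the legs, edges and vertices of the boundary cycle.

\begin{prop}\label{prop:center}
The anyon lattice of $\FZ_1(\CX)$ has an on-site structure whose sites are indexed by the edges and vertices of the dual lattice. If each of the $m$ vertices of the boundary cycle of $\Gamma_\Lambda$ carries an outer leg labeled by $U$, then $\Sk(\Lambda;U^{\otimes m})$ is a tensor product over the edges and vertices of $\Gamma_\Lambda$. Away from the boundary its factors are the sites of the infinite lattice, and each $\E(e)$ with $e\subset\Lambda$ acts on factors within a bounded distance of $e$.
\end{prop}
\begin{proof}
A vertex space in \eqref{eq:sk} that involves $U$ is infinite-dimensional for every choice of edge labels. For each choice fix a unitary from it to $\ell^2$, using the same unitaries at all interior vertices. Then
\[
\Sk(\Lambda;U^{\otimes m})=\bigotimes_{\text{edges}}\mathbb C^{\Irr\CX}\otimes\bigotimes_{\text{vertices}}\ell^2 .
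\]
In terms of \eqref{eq:sk}, an operator on a vertex factor changes only the vector at that vertex. An operator on an edge factor changes only that label and the vectors at its two ends. Both depend only on the labels at the vertices involved. By (S1), such an operator belongs to $\E(\Lambda_0)$ for any rectangle $\Lambda_0$ whose boundary cycle encloses these vertices. By (S2), the resulting element of the anyon lattice does not depend on $\Lambda_0$. This defines the sites. Conversely, let $e$ be an edge of $\Zb^2$, viewed as a rectangle with two points. By (S2), $\E(e)$ acts only on the factors in or adjacent to $\Gamma_e$.
\end{proof}

Fix an isometry $j:\one\to U$. When all four labels at a vertex are $\one$, we choose the unitary above so that it sends $j$ to the first basis vector of $\ell^2$. Each site now has a distinguished minimal projection: onto the label $\one$ for an edge, and onto the first basis vector for a vertex.

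For an edge $e$ of $\Zb^2$, let $q_e$ be the distinguished projection of the dual edge. By (S1), $q_e\in\E(e)$. For $f\in\Zb^2$, let $t_f=\Ind(jj^*)\in\E(f)$. It applies $jj^*$ to the tail ending at $f$.

\begin{lem}\label{lem:empty}
The projections $q_e$ and $t_f$ commute with each other.
\begin{enumerate}
\item For a rectangle $\Lambda$, the range of $\prod_{e\subset\Lambda}q_e\prod_{f\in\Lambda}t_f$ is a subobject of $R_\Lambda$ isomorphic to $\Ind(\one)$.
\item On the joint range of the four projections $q_e$ at the vertex where the tail of $f$ starts, $t_f$ equals the distinguished projection of that vertex.
\end{enumerate}
\end{lem}
\begin{proof}
Commutativity and (2) are read off from \eqref{eq:sk}. The product in (1) erases all interior edges and all tails, and leaves the boundary cycle. Its range is thus the string-net space of an annulus with empty inner boundary, compatibly with gluing at the outer boundary. This represents $\Ind(\one)$.
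\end{proof}

\section{Anyon lattices of conformal nets}\label{sec:net}

In this section, we construct an on-site structure on the anyon lattice of the representation category of a conformal net.

\subsection{Definitions and examples}

A \emph{completely rational conformal net} is an irreducible, diffeomorphism covariant, positive energy local net $I\mapsto A(I)\subset B(H_0)$ on $S^1=\Rb\cup\{\infty\}$ that is split, strongly additive and of finite two-interval index. To include non-chiral edges, we also allow the tensor product of such a net with the mirror image of another one. These products fall under the general hypotheses of \cite{KLM01}. We use the following facts.
\begin{itemize}
\item[(N1)] Each $A(I)$ is a type III factor, and $A(I)'=A(I')$ for the complementary interval $I'$. Removing a point from $I$ does not change the algebra generated. If $\overline I$ lies in the interior of $J$, there is a type I factor between $A(I)$ and $A(J)$. A diffeomorphism supported in $I$ is implemented by a unitary of $A(I)$. Hence orientation preserving diffeomorphisms between intervals induce isomorphisms of their algebras, and $A$ is defined on any oriented circle.
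\item[(N2)] The transportable endomorphisms of finite dimension that are localized in bounded intervals of $\Rb$ form a modular tensor category $\CB$. Its tensor product is composition, with $t\otimes1=t$ and $1_\rho\otimes t=\rho(t)$. We use the braiding with $\beta_{\rho,\sigma}=1$ when $\rho$ is localized to the right of $\sigma$. If $\rho,\sigma$ are localized in $J$, then $\Hom(\rho,\sigma)$ is the space of intertwiners in $A(J)$ between their restrictions to $A(J)$. Each $\rho$ extends to a representation $H_\rho$ of $A$ on the space $H_0$. Every representation of $A$ is a direct sum of irreducible ones of this form \cite{KLM01}.
\item[(N3)] Let $\Sigma$ be a union of $n$ intervals $I_i$ with disjoint closures. Put $A(\Sigma)=\bigvee_iA(I_i)\simeq\bigotimes_iA(I_i)$, and let $\hat A(\Sigma)$ be the commutant of the algebras of the $n$ gaps. Then $A(\Sigma)\subset\hat A(\Sigma)$ is an irreducible subfactor of index $(\dim\CB)^{n-1}$ \cite[Sections 5 and 6]{KLM01}.
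\item[(N4)] Suppose that the interiors of finitely many intervals cover a circle, and that their algebras act normally on a Hilbert space. Suppose that the actions agree on overlaps, and that the algebras of subintervals with disjoint interiors commute. Then the actions extend to a representation of $A$ \cite[Lemma 1.9]{BDH15}.
\end{itemize}

\begin{expl}\label{expl:nets}
The nets of $SU(N)_k$ \cite{Xu00}, of the unitary Virasoro minimal models \cite{KL04} and of even positive definite lattices \cite{DX06} are completely rational.
\end{expl}

Let $R=\bigoplus_{b\in\Irr\CB}b^*\otimes H_b$. This object is ample, and there is a natural unitary
\begin{equation}\label{eq:regular}
\Hom(\one,\lambda\otimes R)\simeq H_\lambda,\qquad\lambda\in\CB^\oplus .
\end{equation}
By the Yoneda lemma, the action of $A$ on the spaces $H_\lambda$ gives normal homomorphisms $A(I)\to\End(R)$, which we omit from the notation. Their images generate $\End(R)=\bigoplus_bB(H_b)$.

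For $\lambda,\rho\in\CB$, the identity of $H_0$ is a unitary $H_{\lambda\rho}\to H_\lambda$ that is natural in $\lambda$. It therefore defines a unitary $\psi_\rho:\rho\otimes R\to R$. For $x$ in the algebra of a bounded interval and $y\in\Hom(\sigma,\rho)$, we have
\begin{equation}\label{eq:psi}
\psi_\rho(1\otimes x)=\rho(x)\psi_\rho,\qquad
\psi_\rho(y\otimes1)=y\,\psi_\sigma,\qquad
\psi_{\rho\sigma}=\psi_\rho(1\otimes\psi_\sigma).
\end{equation}
Indeed, under \eqref{eq:regular} the two sides of these equations are $\lambda\rho(x)$, $\lambda(y)$ and $1$, respectively. One can think of $R$ as a hole whose boundary circle carries $A$, and of $\psi_\rho$ as a $\rho$-strand ending on that circle.

\subsection{Star algebras}

A \emph{star} is an embedded tree with a center outside $V$, joined by $n\ge2$ arms to distinct points of $V$, and avoiding $V$ otherwise. We orient the arms outwards, number them clockwise, and bend each so that it reaches its end from the west.

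\begin{defn}
Assign a bounded interval $J_i$ to the $i$-th arm of a star $v$. The \emph{star algebra} $\St_v\subset\E(v)$ is the von Neumann algebra generated by the following operators:
\begin{itemize}
\item the elements of $A(J_i)$, acting at the end of the $i$-th arm;
\item for $\rho_i$ localized in $J_i$ and $t\in\Hom(\one,\rho_1\otimes\dots\otimes\rho_n)$, the operator $W(t)$ that creates strands $\rho_i$ at the center by $t$, leads them along the arms, and absorbs them by the $\psi_{\rho_i}$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:star}
Let $\Sigma$ be a union of bounded intervals $I_1<\dots<I_n$ with disjoint closures. Let $g_i$ be compactly supported diffeomorphisms of $\Rb$ with $g_i(I_i)=J_i$.
\begin{enumerate}
\item There is a normal isomorphism $\kappa:\hat A(\Sigma)\to\St_v$ that restricts to the isomorphisms $A(I_i)\to A(J_i)$ induced by the $g_i$.
\item If $e$ is the path formed by two arms, with ends $f,f'$, then $\E(e)\subset\St_v\vee\E(f)\vee\E(f')$.
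\end{enumerate}
\end{lem}
\begin{proof}
Let $u$ be a local unitary implementing $g_i$. If $\rho$ is localized in $I_i$, then $\rho'=\Ad u\circ\rho\circ\Ad u^*$ is localized in $J_i$, and $z=u\rho(u^*)$ is a unitary in $\Hom(\rho,\rho')$. By \eqref{eq:psi}, $\psi_{\rho'}(z\otimes1)=u\psi_\rho(1\otimes u^*)$. Conjugating by these unitaries at the ends of the arms, we may assume that $J_i=I_i$ and $g_i=\mathrm{id}$. By an isotopy of ribbon diagrams, we may also assume that the ends lie in order on a horizontal line, and that the $j$-th arm passes south of the first $j-1$ ends.

(1) Let $\kappa_0:A(\Sigma)\to\End(R^{\otimes n})$ be the normal homomorphism through which $A(I_i)$ acts on the $i$-th factor. A \emph{tuple} is a family $(\rho_i)$ with $\rho_i$ localized in $I_i$. We write $\rho=\rho_1\cdots\rho_n$. Tuples are composed componentwise. This agrees with composing their products, because disjointly localized endomorphisms commute. Define a unitary
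\[
\Theta_\rho:\rho\otimes R^{\otimes n}\to R^{\otimes n}
\]
by braiding $\rho_j$ past the first $j-1$ copies of $R$ and then applying $\psi_{\rho_1}\otimes\dots\otimes\psi_{\rho_n}$.

Call $y=y_1\cdots y_n$, with $y_i\in\Hom(\sigma_i,\rho_i)$, a \emph{product morphism}. It lies in $A(\Sigma)$. For such $y$ and for $x\in A(\Sigma)$, equation \eqref{eq:psi} gives
\[
\Theta_\rho(1\otimes\kappa_0(x))=\kappa_0(\rho(x))\Theta_\rho,\qquad
\Theta_\rho(y\otimes1)=\kappa_0(y)\Theta_\sigma,\qquad
\Theta_{\rho\tau}=\Theta_\rho(1\otimes\Theta_\tau).
\]
In the last equation the two diagrams differ only by the crossings $\beta_{\rho_j,\tau_i}$ with $j>i$, and these are identities by (N2).

For tuples $\sigma,\rho$ and $t\in\Hom(\sigma,\rho)$, put $W(t)=\Theta_\rho(t\otimes1)\Theta_\sigma^*$. This extends the earlier notation. The map $W$ preserves composition and adjoints, and
\begin{equation}\label{eq:W}
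W(t)\kappa_0(\sigma(x))=\kappa_0(\rho(x))W(t),\qquad W(y)=\kappa_0(y),\qquad W(t\otimes1_\tau)=W(t).
\end{equation}

We recall a fact about an irreducible type III subfactor $N\subset M$ of finite index \cite{LR95,ILP98}. Let $\alpha$ run over representatives of the irreducible endomorphisms of $N$, and put $M_\alpha=\{t\in M: tx=\alpha(x)t\text{ for all }x\in N\}$. Then $\sum_\alpha d(\alpha)\dim M_\alpha=[M:N]$. Moreover, bases of the spaces $M_\alpha$ together form a basis of the left $N$-module $M$, with normal coefficient maps.

Apply this to $A(\Sigma)\subset\hat A(\Sigma)$. Tuples of representatives of simple objects restrict to inequivalent irreducible endomorphisms of $A(\Sigma)$. Each space $\Hom(\one,\rho)$ commutes with the algebras of the gaps, so it lies in $\hat A(\Sigma)_\rho$. The sum of $d(\rho)\dim\Hom(\one,\rho)$ over these tuples is $(\dim\CB)^{n-1}$, which is the whole index by (N3). So bases of these spaces form a basis $(t_k)$ of $\hat A(\Sigma)$ over $A(\Sigma)$. Define a normal unital linear map by
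\[
\kappa\Big(\sum_kx_kt_k\Big)=\sum_k\kappa_0(x_k)W(t_k).
\]
Any tuple decomposes into simple ones by product morphisms. Hence $\kappa(xt)=\kappa_0(x)W(t)$ for every tuple $\rho$ and every $t\in\Hom(\one,\rho)$. If also $s\in\Hom(\one,\sigma)$, then $(xt)(x's)=x\rho(x')\cdot(t\otimes1_\sigma)s$. So $\kappa$ is multiplicative by \eqref{eq:W}.

Now let $t\in\Hom(\sigma,\rho)$. Choose a conjugate tuple $\bar\sigma$ and product morphisms $r:\one\to\bar\sigma\sigma$ and $\bar r:\one\to\sigma\bar\sigma$ with $\sigma(r^*)\bar r=1$. Then $t=\rho(r^*)\cdot(t\otimes1_{\bar\sigma})\bar r$, and therefore
\[
\kappa(t)=\kappa_0(\rho(r^*))W(t)\kappa_0(\bar r)=W(t)\kappa_0(\sigma(r^*)\bar r)=W(t).
\]
In particular $\kappa(t_k^*)=\kappa(t_k)^*$, so $\kappa$ is a $*$-homomorphism. It is injective because $\hat A(\Sigma)$ is a factor. Its image is $\St_v$.

(2) The algebra $\St_v$ contains the star algebra of the two arms, so we may assume $n=2$. The maps $j_\rho=\psi_\rho(1\otimes\iota):\rho\to R$ are isometries. For $t\in\Hom(\sigma_1\sigma_2,\rho_1\rho_2)$, the operator $W(t)\in\St_v$ satisfies
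\[
W(t)(j_{\sigma_1}\otimes j_{\sigma_2})=(j_{\rho_1}\otimes j_{\rho_2})\,t.
\]
Multiplying on both sides by elements of $\E(f)\vee\E(f')$, we obtain all operators $(k_1\otimes k_2)\,t\,(l_1\otimes l_2)^*$ with $k_i:\rho_i\to R$ and $l_i:\sigma_i\to R$. These span a weakly dense subspace of $\End(R\otimes R)$.
\end{proof}

Consider a planar graph that is a union of stars meeting only at points of $V$. The arms that end at a given point arrive side by side from the west. We call an assignment of intervals to the arms \emph{ordered} if, at each point of $V$, the intervals have disjoint closures and an arm further to the right has an interval further to the right. Here right and left refer to the orientation of the arms, so that right means south at the point of arrival. The complementary intervals in $S^1$ are the \emph{gaps} of that point.

\begin{lem}\label{lem:commute}
For an ordered assignment, distinct star algebras commute. Every star algebra commutes with the algebras of all gaps of points of $V$.
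\end{lem}
\begin{proof}
By \eqref{eq:psi}, $\psi_\rho(1\otimes x)=x\psi_\rho$ if $x$ is localized away from $\rho$. This extends to the gap containing $\infty$ by strong additivity. By the proof of Lemma \ref{lem:star}, a star algebra is spanned by the products $\kappa_0(x)W(t)$ with $t\in\Hom(\one,\rho)$. It remains to exchange the heights of two diagrams $W(t)$ and $W(t')$ lying over different stars. They meet only at common ends. There the strand $\rho$ that arrives further south is localized to the right of the other strand $\sigma$. So
\[
\psi_\rho(1\otimes\psi_\sigma)=\psi_{\rho\sigma}=\psi_{\sigma\rho}=\psi_\sigma(1\otimes\psi_\rho)(\beta_{\rho,\sigma}\otimes1).
\]
This is exactly the move that slides the two endpoints past each other.
\end{proof}

\subsection{The on-site structure}

Star algebras are of type III. We split each of them into a type I factor and $n$ other pieces, and assemble these pieces into circles around the faces of the graph.

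\begin{prop}\label{prop:faces}
Consider a connected union of stars with an ordered assignment, in which every face has finitely many sides. There are mutually commuting von Neumann algebras $F_v$ and $F_\phi$, indexed by the stars $v$ and the faces $\phi$, with the following properties.
\begin{enumerate}
\item Each $F_v$ is a type I factor, and $F_v\subset\St_v\subset F_v\vee\bigvee_\phi F_\phi$, where $\phi$ runs over the faces at the center of $v$.
\item Each $F_\phi$ is a direct sum of type I factors. It is generated by the algebras of the gaps that face $\phi$, together with subalgebras of the star algebras along $\phi$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a star $v$, and use Lemma \ref{lem:star} to identify $\St_v$ with $\hat A(\Sigma)\subset B(H_0)$. Enlarge each gap $G$ of $\Sigma$ twice at both ends, $G\subset G^1\subset G^2$, keeping the closures of the intervals $G^2$ disjoint. Call the two components of $G^1\setminus G$ \emph{collars}. Choose type I factors
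\[
A(G^1)\subset P_G\subset A(G^2).
\]
Any two nonzero normal representations of a type III factor on separable Hilbert spaces are unitarily equivalent. So there is an isomorphism $\alpha_G:B(H_0)\to P_G$ that is the identity on $A(G^1)$. Put $F_v=(\bigvee_GP_G)'$. Then $B(H_0)=F_v\otimes\bigotimes_GP_G$, and Haag duality gives
\begin{equation}\label{eq:split}
\hat A(\Sigma)=F_v\otimes\bigotimes_G\alpha_G(A(G')).
\end{equation}
We call the interval $G'$, with its action through $\alpha_G$, a \emph{bridge}. If $G$ lies between $I_i$ and $I_{i+1}$, with indices modulo $n$, then $G'$ starts with the collar at the left end of $I_{i+1}$ and finishes with the collar at the right end of $I_i$. On these collars $\alpha_G$ is the identity.

Associate the right side of each arm with the right end of its interval, and the left side with the left end. The corner between arms $i$ and $i+1$ of a star is on the right of arm $i$ and on the left of arm $i+1$. It thus corresponds to the gap between $I_i$ and $I_{i+1}$, and so to a bridge. Since the assignment is ordered, each corner at a point of $V$ corresponds in the same way to a gap of that point.

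Going around a face $\phi$, we meet bridges and gaps alternately. Enlarge each gap by the two adjacent collars, transported by the maps $g_i$, and glue it to the neighboring bridges along them. A collar at a right end finishes a bridge and precedes a gap. A collar at a left end follows a gap and starts a bridge. The result is therefore a smooth oriented circle $S_\phi$.

The algebras of the bridges and of the enlarged gaps act normally in a local algebra of the anyon lattice, and their actions agree on the collars. By \eqref{eq:split} and Lemma \ref{lem:commute}, the algebras of all bridges, all unenlarged gaps and all $F_v$ commute with each other. By strong additivity, the commutation hypothesis of (N4) follows. We obtain a representation of $A$ on $S_\phi$. Let $F_\phi$ be the von Neumann algebra it generates. By (N2), it is a direct sum of type I factors. It is generated by the bridges and gaps of $\phi$. Each bridge and each gap belongs to exactly one face, so the remaining assertions follow from \eqref{eq:split}.
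\end{proof}

Color the unit squares with corners in $\Zb^2$ as a chessboard.

\begin{thm}\label{thm:net}
The anyon lattice $\E_\CB$ has an on-site structure with one site for each square.
\end{thm}
\begin{proof}
Join the center of each black square to its four corners. The faces of this graph correspond to the white squares. Apply Proposition \ref{prop:faces}, making all choices periodic. Each of the resulting algebras lies in the algebra of a bounded block around its square.

Each $\E(f)$ is generated by the algebras of its two intervals and its two gaps, so it lies in the join of nearby algebras $F_v$ and $F_\phi$. Each edge $e$ of $\Zb^2$ is a side of a black square, so the same holds for $\E(e)$ by Lemma \ref{lem:star}(2). A central element of $F_\phi$ therefore commutes with every $\E(e)$, and is a scalar by Lemma \ref{lem:basic}. Thus $F_\phi$ is a type I factor.
\end{proof}

Let $\Lambda\subset\Zb^2$ be a rectangle with at least two points in each direction. Its \emph{boundary squares} are the unit squares with some but not all corners in $\Lambda$. They form a ring of alternating colors. Let $N$ be their number. Divide $S^1$ into $N$ equal arcs, and match the arcs with the boundary squares in cyclic order.

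\begin{prop}\label{prop:finite}
The representation $H_{R_\Lambda}$ of $A$ is a tensor product of Hilbert spaces indexed by the squares with a corner in $\Lambda$. Away from the boundary, its factors are the sites of Theorem \ref{thm:net}. Each $\E(e)$ with $e\subset\Lambda$ acts within a bounded distance of $e$. For a suitable direction of the matching, the algebra of each arc acts within a bounded distance of its square. The bounds do not depend on $\Lambda$.
\end{prop}
\begin{proof}
Take $V=\Lambda\cup\{o\}$, with $o$ far to the east. Join the center of each black square to its corners in $\Lambda$. Join the centers of the black boundary squares also to $o$, by disjoint arms outside the rectangle. The faces of this graph again correspond to the white squares. At $o$, assign to the arms every second arc, with $\infty$ in the gap that faces the unbounded face. At the points of $\Lambda$ and at the interior stars, repeat the choices of Theorem \ref{thm:net}.

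By \eqref{eq:regular}, $\Hom(\one,R_\Lambda\otimes R)=H_{R_\Lambda}$, and $A$ acts on this space through the copy of $R$ at $o$. As before, Lemmas \ref{lem:basic}(1) and \ref{lem:star}(2) show that the algebras of Proposition \ref{prop:faces} generate $\End(R_\Lambda\otimes R)$. This algebra acts irreducibly on $H_{R_\Lambda}$. So their images are commuting type I factors that generate all bounded operators, and they give the tensor decomposition.

The argument for the locality of $\E(e)$ in Theorem \ref{thm:net} does not involve $\E(o)$, so it still applies. The algebra of an arc lies in $\St_v$ if its square $v$ is black, and in $F_\phi$ if its square $\phi$ is white. Its locality follows from Proposition \ref{prop:faces}.
\end{proof}

\section{Lattice models of enriched fusion categories}\label{sec:enriched}

In this section, we construct the model of an enriched fusion category, and compute its bulk and its edge.

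\subsection{Definitions and examples}

\begin{defn}
An \emph{edge datum} consists of a net $A$ as in Section \ref{sec:net}, with representation category $\CB$, a fusion category $\CX$, and a braided tensor functor $\varphi:\overline\CB\to\FZ_1(\CX)$.
\end{defn}

The canonical construction \cite{MP19,KYZZ21} turns this into a $\CB$-enriched monoidal category $\BX$. Its hom objects $[x,y]\in\CB$ are defined by
\begin{equation}\label{eq:hom}
\Hom_\CB(b,[x,y])=\Hom_\CX(\ff\varphi(b)\otimes x,y).
\end{equation}
Since $\CB$ is non-degenerate, the $E_1$-center $\CC=\FZ_1(\BX)$ is the centralizer of $\varphi(\overline\CB)$ in $\FZ_1(\CX)$ \cite{KZ18a}, \cite[Section 5.4]{KYZZ21}. It is modular, and $\FZ_1(\CX)\simeq\overline\CB\boxtimes\CC$ \cite{Mue03}. Hence
\begin{equation}\label{eq:stack}
\CB\boxtimes\FZ_1(\CX)\simeq\CB\boxtimes\overline\CB\boxtimes\CC\simeq\FZ_1(\CB)\boxtimes\CC.
\end{equation}

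\begin{expl}\label{expl:edges}
For trivial $A$ we get $\CC=\FZ_1(\CX)$, the case of Levin and Wen. For $\CX=\CB$ we get $\CC=\CB$ with its canonical edge. In general we get every $\CC$ that is unitarily Witt equivalent to $\CB$, that is, such that $\overline\CB\boxtimes\CC$ is a Drinfeld center. By Example \ref{expl:nets}, this includes $SU(N)_k$ and the Ising category. It includes the Fibonacci categories, because $SU(2)_3$ is the product of one of them with $SU(2)_1$ or its reverse.
\end{expl}

\subsection{The bulk}

Consider the anyon lattice of the category \eqref{eq:stack}. Since ample objects are unique, the two ends of \eqref{eq:stack} give
\begin{equation}\label{eq:two}
\E_\CB\otimes\E_{\FZ_1(\CX)}=\E_{\FZ_1(\CB)}\otimes\E_\CC .
\end{equation}
The left side has an on-site structure by Theorem \ref{thm:net} and Proposition \ref{prop:center}. This is our spin system. On the right side we have the projections $q_e,t_f\in\E_{\FZ_1(\CB)}$ of Lemma \ref{lem:empty}, for the fusion category $\CB$, and the projections $p_f\in\E_\CC$. Define
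\begin{equation}\label{eq:H}
H=\sum_e(1-q_e)+\sum_f(1-t_f)+\sum_f(1-p_f).
\end{equation}

\begin{thm}\label{thm:bulk}
For every edge datum, after grouping sites, $H$ is a translation invariant, finite-range commuting projector Hamiltonian on a square lattice with one copy of $\ell^2$ per site. It has the following properties.
\begin{enumerate}
\item There is a unique state $\omega$ that vanishes on every term. It is pure and locally normal. In its GNS representation, $H$ has a one-dimensional kernel and a gap of at least $1$.
\item If $x$ is supported in a rectangle, and $P$ is the ground space projection of a rectangle larger by a fixed margin, then $PxP=\omega(x)P$.
\item Haag duality for cones holds up to a bounded distance.
\item Every sector is a direct sum of irreducible ones, and the category of anyons is braided equivalent to $\FZ_1(\BX)$.
\end{enumerate}
\end{thm}
\begin{proof}
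The terms commute by Lemma \ref{lem:empty}. They are periodic, and each lies in the algebra of a point or an edge. This gives the first assertion.

Apply Proposition \ref{prop:center} to $\FZ_1(\CB)$. For each $f$, group the sites at the south-west vertex and at the south and west sides of the dual square around $f$. They form a copy of $B(\ell^2)$. Let $m_f$ be the product of their distinguished minimal projections. This identifies the right side of \eqref{eq:two} with the anyon lattice of $\CC$ for the ample object $\ell^2\otimes R$, where $R$ is the ample object used for $\E_\CC$. The identification is periodic and moves supports by a bounded distance. So the sites of our spin system form an on-site structure on this anyon lattice of $\CC$. Moreover, $m_fp_f$ is a projection onto a copy of $\one$ in $\ell^2\otimes R$.

By Lemma \ref{lem:empty}(2), each of $q_e,t_f,p_f$ dominates a product of nearby projections $m_{f'}p_{f'}$. Conversely, each $m_fp_f$ dominates a product of nearby projections from \eqref{eq:H}. Thus \eqref{eq:ltqo}, applied to the projections $m_fp_f$, gives (2) and the uniqueness of $\omega$. It also follows that the kernel of $H$ in $K_\one$ is the vacuum line. The spectrum of a sum of commuting projections consists of integers, which proves (1). Finally, (3) and (4) are Proposition \ref{prop:sectors}.
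\end{proof}

\begin{cor}
Every modular tensor category that is unitarily Witt equivalent to a product of representation categories of completely rational conformal nets and their reverses is the category of anyons of a planar commuting projector Hamiltonian.
\end{cor}

\begin{rem}
The arguments of \cite{Kit06,KS20} use thermal states of finite-dimensional spins. In our models the excited levels are infinitely degenerate, so these arguments do not apply.
\end{rem}

\subsection{The edge}

Let $\Lambda$ and $N$ be as in Proposition \ref{prop:finite}. Assign nonzero objects $x_1,\dots,x_m\in\CX$ to the vertices of the boundary cycle of $\Gamma_\Lambda$, and put $w=x_1\otimes\dots\otimes x_m$. The labels other than $\one$ are edge defects. Also choose a nonzero anyon $c\in\CC$ and a point $f_0\in\Lambda$. We view $\CC$ as a subcategory of $\FZ_1(\CX)$.

\begin{thm}\label{thm:edge}
There is a finite tensor product $\CH_\Lambda$ of Hilbert spaces located in or next to the rectangle, and a commuting projector Hamiltonian $H_\Lambda$ on it, with the following properties. The range of $H_\Lambda$ and the distance bounds below do not depend on $\Lambda$.
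\begin{enumerate}
\item Beyond a bounded distance from the boundary, the sites and terms are those of Theorem \ref{thm:bulk}, except that one term at $f_0$ is changed if $c\ne\one$.
\item The net $A$ acts on $\CH_\Lambda$ and commutes with every term. The algebra of each of the $N$ arcs acts within a bounded distance of its boundary square.
\item As a representation of $A$,
\[
\ker H_\Lambda\simeq H_{[w,\ff(c)]}.
\]
\end{enumerate}
In particular, with no bulk anyon and two edge defects $x$ and $y^*$, the kernel is $H_{[x,y]}$.
\end{thm}
\begin{proof}
Define a $*$-functor $\Phi$ from $(\CB\boxtimes\FZ_1(\CX))^\oplus$ to representations of $A$, preserving direct sums, by
\[
\Phi(\lambda\boxtimes z)=H_\lambda\otimes\Hom_\CX(U^{\otimes m},\ff z).
\]
Let $R$ be the external product of the ample objects of Sections \ref{sec:net} and \ref{sec:center}, and put $\CH_\Lambda=\Phi(R_\Lambda)$. By Propositions \ref{prop:finite} and \ref{prop:center}, this is a spin system with the required interior sites. On it the algebras $\E(e)$ and the algebras of the arcs act locally.

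Keep the terms of \eqref{eq:H} with $e\subset\Lambda$ and $f\in\Lambda$. If $c\neq\one$, replace $p_{f_0}$ by a projection onto a copy of $c$. On the $i$-th outer leg add the term $1-b_i$, where $b_i$ projects onto a copy of $x_i$ in $U$. This term acts only at its vertex and the adjacent edges. The terms $b_i$ and the action of $A$ are natural endomorphisms of $\Phi$, and they commute with each other. So they commute with all the other terms. This proves (1) and (2).

In $\FZ_1(\CB)=\CB\boxtimes\overline\CB$ we have $\Ind(\one)=\bigoplus_{b\in\Irr\CB}b\boxtimes b^*$. By Lemma \ref{lem:empty}(1), the joint range of the bulk projections in $R_\Lambda$ is therefore
\[
\Ind(\one)\boxtimes c=\bigoplus_b b\boxtimes\big(\varphi(b^*)\otimes c\big)\ \in\ \CB\boxtimes\FZ_1(\CX).
\]
Apply $\Phi$, and then the projections $b_i$. Using \eqref{eq:hom}, we obtain
\[
\ker H_\Lambda\simeq\bigoplus_bH_b\otimes\Hom_\CX\big(w,\ff\varphi(b^*)\otimes\ff(c)\big)
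\simeq\bigoplus_bH_b\otimes\Hom_\CB\big(b,[w,\ff(c)]\big)=H_{[w,\ff(c)]}.
\]
The last assertion follows from $[x\otimes y^*,\one]\simeq[x,y]$.
\end{proof}

Every representation of $A$ carries a stress tensor $T$ with $T(1)=L_0\ge0$. For a real smooth function $h$ supported in an interval $I$, the operator $T(h)$ is essentially self-adjoint on the finite energy vectors, and its closure is affiliated with the image of $A(I)$ \cite{DFK04,Car04,Wei06}. In the non-chiral case, $T$ denotes the sum of the two energy densities. Choose a partition of unity $(h_j)$ on $S^1$ in which each $h_j$ is supported in three consecutive arcs. Define on $\CH_\Lambda$
\[
H_{\mathrm{edge}}=\frac{2\pi}{N}\sum_jT(h_j)=\frac{2\pi}{N}L_0 .
\]

\begin{cor}\label{cor:spectrum}
The operator $H_{\mathrm{edge}}$ is a sum of finite-range, possibly unbounded, boundary terms that commute with every term of $H_\Lambda$. Below the energy $1$, the spectrum of $H_\Lambda+H_{\mathrm{edge}}$ coincides, with multiplicities, with that of $\frac{2\pi}{N}L_0$ on $H_{[w,\ff(c)]}$.
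\end{cor}
\begin{proof}
The first assertion follows from Theorem \ref{thm:edge}(2) and strong additivity. The operators $H_\Lambda$ and $H_{\mathrm{edge}}$ are positive and commute, and $H_\Lambda$ has integer spectrum. So all states of energy less than $1$ lie in $\ker H_\Lambda$. Now apply Theorem \ref{thm:edge}(3).
\end{proof}

\begin{rem}
For the canonical edge $\CX=\CB$ without defects or anyons, the ground space is the vacuum representation $H_0$. Let $I$ be a union of consecutive arcs. A lattice operator supported far from the boundary squares of $I'$ commutes with $A(I')$. By Haag duality, its compression to the ground space lies in $A(I)$. Conversely, every element of $A(I)$ is realized near the squares of $I$. So the boundary algebra of the model is the conformal net itself, up to a bounded shift of endpoints.
\end{rem}

\begin{rem}
Theorems \ref{thm:bulk} and \ref{thm:edge} realize both sides of the boundary-bulk relation of \cite{KZ18b,KZ20} in one microscopic model. The edge defects are labeled by the objects of $\BX$, the edge spectra are its hom objects, and the bulk anyons form its $E_1$-center. We have not identified the composition maps of $\BX$ with products of lattice operators.
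\end{rem}

\end{document}
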